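# Matsusaka's big theorem and boundedness of Fano varieties in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be an ample divisor on a smooth projective $n$-fold $X$ in positive characteristic. We prove that $2K_X+mL$ is very ample for $m\ge(4n)^{2n}$. We prove Matsusaka's big theorem for regular varieties over arbitrary fields of positive characteristic, and we show that geometrically reduced regular Fano $n$-folds form a bounded family over $\mathbb Z$. If the characteristic exceeds a bound depending only on $n$, then every regular Fano $n$-fold is smooth and has $H^i(X,\mathcal O_X)=0$ for all $i>0$.

## 1. Introduction

Schröer [Sch] asked whether, or to what extent, the vanishing $H^i(X,\mathcal O_X)=0$ for $i>0$ holds for Fano and weak Fano varieties in characteristic $p$. He constructed regular weak del Pezzo surfaces with $H^1\neq0$ over imperfect fields of characteristic 2. Regular del Pezzo surfaces with $H^1\ne0$ were later found by Maddock [Mad] for $p=2$ and by Tanaka [Ta2] for $p=3$. Waldron and Witaszek [WW] recently found a smooth Fano fourfold with $H^1\neq0$ for $p=2$.

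We show that, for Fano varieties of any given dimension, such examples exist in only finitely many characteristics. To do so we extend three basic theorems to characteristic $p$: the very ampleness theorem of Demailly [Dem], Matsusaka's big theorem [Mat, KoM], and the boundedness theorem of Kollár–Miyaoka–Mori [KMM].

Throughout, $n\geq 1$, and fields have characteristic $p>0$ unless stated otherwise. **No constant depends on the field or on $p$.**

A *regular Fano variety* over $k$ is a regular projective variety $X$ with $H^0(X,\mathcal O_X)=k$ and $-K_X$ ample. A class of varieties is *bounded over $\mathbb Z$* if there is a flat projective family $\mathcal X\to S$, with $S$ of finite type over $\mathbb Z$, such that each member $X/k$ is the fibre over a $k$-point of $S$.

**Theorem A.** *Let $X$ be a smooth projective $n$-fold over an algebraically closed field, and let $L$ be an ample divisor. Then $2K_X+mL$ is very ample for every $m\ge(4n)^{2n}$.*

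**Theorem B.** *For all $n$ and $v$ there is an integer $m_0(n,v)$ with the following property. Let $X$ be a regular projective $n$-fold over a field $k=H^0(X,\mathcal O_X)$. Let $L$ be an ample divisor with $L^n\le v$ and $K_X\cdot L^{n-1}\le v$. Then $mL$ is very ample for every $m\ge m_0(n,v)$.*

**Theorem C.** *Geometrically reduced regular Fano $n$-folds, and in particular smooth Fano $n$-folds, are bounded over $\mathbb Z$. They satisfy $(-K_X)^n\le\beta_n^{\,n}$, where*
$$\beta_n=\bigl(2n(n+1)\bigr)^{(n+1)(2^n-1)}.$$

**Theorem D.** *For every $n$ there is an integer $p_0(n)$ such that every regular Fano $n$-fold $X$ over a field $k$ of characteristic $p>p_0(n)$ has the following properties.*

1. *$X$ is smooth over $k$.*
2. *$H^i(X,\mathcal O_X)=0$ for all $i>0$.*
3. *$X_{\bar k}$ is separably rationally connected, is Frobenius split, and lifts to the Witt vectors of $\bar k$. In particular Kodaira vanishing holds on $X$.*

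Here are three immediate consequences.

- Smooth $n$-folds with $K_X$ ample and $K_X^n\le v$ are bounded over $\mathbb Z$.
- Over a finite field there are only finitely many smooth Fano $n$-folds.
- For $p>p_0(n)$, a Fano contraction of relative dimension $n$ with smooth total space has smooth general fibres, whatever the dimension of the base.

The form of the statements is forced by known examples. In Theorem A one cannot replace $2K_X$ by $K_X$, even for surfaces [GZZ]. In Theorem C one cannot drop geometric reducedness [Ta2]. In Theorem D the bound $p_0(n)$ cannot be independent of $n$ [Tot].

We do not make $m_0$ or $p_0$ explicit, and we do not treat weak Fano varieties.

### Previous results

In characteristic $p$, these problems had been solved only in low dimensions.

For surfaces, Matsusaka's theorem is due to Matsusaka–Mumford [MM], and effective very ampleness is treated by Di Cerbo–Fanelli [DCF]. Boundedness of polarized threefolds was studied by Matsusaka and by Kollár. Uniform bounds as in Theorem A were open for $n\ge3$; see [Rös]. The preprint arXiv:1303.2349 announced a freeness theorem of Angehrn–Siu type together with a very ampleness bound, but the Angehrn–Siu theorem is now known to fail in characteristic $p$ [GZZ].

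Smooth Fano threefolds have been classified (see [Ta3]), and they satisfy the vanishing above [SB, KT]. For singular threefolds in large characteristic see [Jia]. Tanaka [Ta1] proved boundedness of geometrically integral regular del Pezzo surfaces. Smoothness of regular del Pezzo surfaces for large $p$ is due to Patakfalvi–Waldron [PW]. Ji–Waldron [JW] obtained partial results on geometric reducedness in higher dimensions.

To my knowledge, all four theorems are new for every $n\ge4$.

### Method

There are two independent ingredients.

The first is a lower bound for Seshadri constants at every point (Theorem 3.1). Its proof follows the pattern of Demailly [Dem], Ein–Lazarsfeld–Nakamaye [ELN] and Ein–Küchle–Lazarsfeld [EKL]: find a gap in a chain of base loci, differentiate, and apply intersection theory. We replace differentiation by the trace of Frobenius, which Mustață–Schwede [MS] related to Seshadri constants. The key observation is that rescaling the divisor until its Seshadri constant lies in $(n,2n]$ supplies all the global generation that this differentiation needs.

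The second is a multiplicity estimate along rational curves that need not be free (Proposition 5.1). The proof in [KMM] uses free curves, and the fourfold of [WW] has none. Our estimate uses a version of the comb smoothing of [KMM] and [Kol, II.7] in which the teeth are formal arcs.

## 2. Preliminaries

Varieties are integral and divisors are Cartier. Intersection numbers are taken over the ground field. We put $\deg x=[k(x):k]$ for a closed point $x$, and $\deg_HZ=H^{\dim Z}\cdot Z$ for a subvariety $Z$. For a morphism $f$ from a smooth projective curve, $D\cdot f$ means $\deg f^*\mathcal O(D)$.

### Changing the ground field

Let $X$ be a regular projective $n$-fold with $H^0(X,\mathcal O_X)=k$, and let $L$ be ample. Then $k$ is algebraically closed in $k(X)$, and $X$ is geometrically irreducible.

The pair $(X,L)$ descends to a finitely generated field $k_0$. Regularity descends, and it is preserved by separable field extensions. Intersection numbers, nefness, very ampleness, geometric reducedness and smoothness are unaffected by any field extension. To study these, we may therefore replace $k$ by any separable extension of $k_0$.

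In particular we may assume that $k$ is finitely generated over an uncountable algebraically closed field $\kappa$. Then $X$ is the generic fibre of a **model** $\phi:W\to B$. This means a flat projective morphism of smooth $\kappa$-varieties such that $B$ is affine, all fibres are irreducible of dimension $n$, and $L$ extends to a $\phi$-ample divisor. We have $K_W|_X\sim K_X$, and we may shrink $B$ freely.

Passing instead to the separable closure, we may assume that $k$ is separably closed and *$F$-finite*, meaning $[k:k^p]<\infty$.

### Quoted results

**(Q1) Bend and break** [Deb, Propositions 3.2 and 3.5]. Let $Y$ be a projective variety over an algebraically closed field, $L$ an ample divisor, and $f:C\to Y$ a nonconstant morphism from a smooth projective curve.

- (a) If $f$ moves in a positive-dimensional family of morphisms that agree with $f$ at $r\ge1$ distinct points of $C$, then $Y$ contains a rational curve of $L$-degree at most $2(L\cdot f)/r$.
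- (b) Suppose that $C=\mathbb P^1$, that $f(0)\ne f(\infty)$, and that $f$ moves in a family of dimension at least 2 fixing the images of $0$ and $\infty$. Then $f_*[C]$ is numerically equivalent to a connected, non-integral, effective cycle of rational curves through $f(0)$ and $f(\infty)$.

**(Q2) Quotients by chains** (Campana, Kollár–Miyaoka–Mori; [Kol, IV.4.16]). Let $V$ be a normal projective variety over an algebraically closed field, with a proper finite-type family of connected 1-cycles. Call two points equivalent if they are equal or joined by a chain of members. Then there are a dense open $V^0\subset V$ and a proper surjection $\pi:V^0\to Z$ whose fibres are equivalence classes. Any two points of a fibre are joined by a chain of at most $2^{\dim V-\dim Z}-1$ members.

**(Q3) Fujita approximation** ([Tak]; [Cut] over arbitrary fields). Let $D$ be a big $\mathbb Q$-divisor on a normal projective $n$-fold, and let $\eta>0$. For all sufficiently divisible $m$, the moving part $P_m$ of $|mD|$, taken on the blow-up of the base ideal, satisfies $P_m^n\ge m^n(\operatorname{vol}(D)-\eta)$.

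**(Q4) Varieties of bounded degree** [Kle, Corollary 6.11]. Geometrically integral subvarieties of $\mathbb P^r$ of degree at most $\delta$, over all fields, have finitely many Hilbert polynomials. Hence they are parametrized by a Hilbert scheme of finite type over $\mathbb Z$, and they are defined by equations of bounded degree.

A geometrically integral $n$-fold of degree $\delta$ spans a linear space of dimension less than $\delta+n$. So in applying (Q4) to $n$-folds it suffices to bound the degree.

### Three lemmas

**Lemma 2.1.** *Let $\phi:W\to B$ be a model. Let $f:C\to W$ be a nonconstant morphism from a smooth projective curve of genus $g$, and let $c\in C$. Then*
$$-K_W\cdot f-g\dim W\ \le\ \dim_{[f]}\operatorname{Hom}(C,W;c\mapsto f(c))\ \le\ 2n\,(L\cdot f).$$
*Consequently $K_X+2nL$ is nef.*

*Proof.* The first inequality is Mori's estimate [Kol, II.1.7].

Since $B$ is affine, all the morphisms in question map into the $n$-dimensional fibre through $f(c)$. Fixing the image of one more point of $C$ therefore lowers the dimension by at most $n$. If the second inequality failed, $f$ would move with $2(L\cdot f)+1$ points fixed. By (Q1a) there would be a curve of $L$-degree less than 1, which is impossible.

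Composing $f$ with a power of Frobenius multiplies degrees by $q=p^e$ and preserves $g$. Letting $q\to\infty$ gives $-K_W\cdot f\le2n(L\cdot f)$. So $K_W+2nL$ is nef on all closed fibres, and hence on $X$. ∎

**Lemma 2.2.** *Let $M$ be an ample divisor on a regular projective $n$-fold $X$. Let $\mathfrak b\ne0$ be an ideal such that $\mathfrak b\otimes\mathcal O(M)$ is globally generated. Let $\rho:X'\to X$ be its blow-up, write $\mathfrak b\mathcal O_{X'}=\mathcal O(-R)$, and put $P=\rho^*M-R$. Let $Z$ be a $d$-dimensional irreducible component of $V(\mathfrak b)$, and let $\nu=\operatorname{ord}_Z\mathfrak b$. Then*
$$0\le P^n\le M^n-\nu^{\,n-d}\deg_MZ.$$
*In particular $\deg_MZ\le M^n$.*

*Proof.* Both $P$ and $\rho^*M$ are nef, so $P^n\geq 0$ and
$$M^n-P^n=\sum_{i=0}^{n-1}R\cdot P^{n-1-i}\cdot(\rho^*M)^i\ \ge\ R\cdot P^{n-1-d}\cdot(\rho^*M)^d.$$
Every component of $R$ contributes nonnegatively to the last number. Over the generic point $\zeta$ of $Z$, the scheme $R$ is $\operatorname{Proj}\bigoplus_j\mathfrak b_\zeta^j/\mathfrak b_\zeta^{j+1}$, and $P$ restricts to $\mathcal O(1)$. So the components dominating $Z$ contribute $e(\mathfrak b_\zeta)\deg_MZ$, where $e$ is the Hilbert–Samuel multiplicity [Ful, §4.3]. Finally, $e(\mathfrak b_\zeta)\ge e(\mathfrak m_\zeta^\nu)=\nu^{n-d}$. ∎

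**Lemma 2.3.** *A projective variety $Z$ over a separably closed field $k$, with ample divisor $H$, has a closed point of degree at most $\deg_HZ$.*

*Proof.* Put $Z'=(Z_{\bar k})_{\rm red}$, and let $\mu$ be the length of the local Artin ring $k(Z)\otimes_k\bar k$. Then $\deg_HZ=\mu\deg_HZ'\ge\mu$.

The field $\bar k(Z')$ is generated by $k(Z)$ over $\bar k$. So it has a separating transcendence basis $z_1,\dots,z_d$ consisting of elements of $k(Z)$. Let $E$ be the separable closure of $k(z_1,\dots,z_d)$ in $k(Z)$. Then $E\otimes_k\bar k$ is a field, and $\bar k(Z')$ is both separable and purely inseparable over it. The two fields are therefore equal, and so $[k(Z):E]=\mu$.

Thus a dense open subset of $Z$ is finite and flat of degree $\mu$ over a smooth $k$-variety. That variety has a $k$-point, and any point above it has degree at most $\mu$. ∎

## 3. Seshadri constants and Theorem A

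In this section $X$ is a regular projective $n$-fold over an $F$-finite field, $K=K_X$, and $x$ is a closed point. Let $\pi:\tilde X\to X$ be the blow-up of $x$, with exceptional divisor $E$. For ample $H$ put
$$\varepsilon(H,x)=\sup\{t:\pi^*H-tE\text{ is nef}\}>0.$$
The divisor $\pi^*H-tE$ is ample for $0<t<\varepsilon(H,x)$. Put $\alpha_n=\frac12(4n)^{2n}$.

**Theorem 3.1.** *Let $G$ be a divisor such that $G$ and $G-K$ are ample. Suppose that $\deg_GZ\ge\alpha_n\deg x$ for every positive-dimensional subvariety $Z\subseteq X$ through $x$. Then $\varepsilon(G,x)>2n$.*

### The trace of Frobenius

Let $q=p^e$, and let $F:X\to X$ be the $e$-th power of the absolute Frobenius. It is finite and flat. Duality gives a trace map $T:F_*\omega_X\to\omega_X$ which induces an isomorphism $F_*\omega_X\cong\mathcal Hom(F_*\mathcal O_X,\omega_X)$. Twisting by a divisor $M$ gives
$$T:F_*\mathcal O(K+qM)\to\mathcal O(K+M).$$
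Write $I^{[q]}$ for the ideal generated by the $q$-th powers of the elements of $I$. We use four facts.

**(T1)** *If $\zeta\in X$ and $g\in\mathcal O_{X,\zeta}$ has order less than $q$, then $T(F_*(g\,\omega_\zeta))=\omega_\zeta$. In particular $T$ is surjective.*

Indeed, $g\notin\mathfrak m_\zeta^{[q]}$, so $g$ is part of a basis of $F_*\mathcal O_\zeta$. Some homomorphism $F_*\mathcal O_\zeta\to\omega_\zeta$ therefore sends $g$ to a generator. By duality it has the form $a\mapsto T(ah)$ with $h\in\omega_\zeta$.

**(T2)** *$T(F_*(I^{[q]}\omega_X))\subset I\omega_X$ for every ideal $I$.* This is the linearity of $T$.

**(T3)** *$\mathfrak m_x^{(l+n-1)q}\subset(\mathfrak m_x^l)^{[q]}$ for $l\ge1$.* This is checked on monomials in $n$ generators of $\mathfrak m_x$.

**(T4)** *If $\varepsilon(H,x)>n$ and $M$ is a fixed divisor, then $F_*\mathcal O(M+qH)$ is globally generated at $x$ for $q\gg0$.*

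Indeed, $\pi^*H-nE$ is ample, so Serre vanishing on $\tilde X$ gives $H^1(X,\mathfrak m_x^{nq}\mathcal O(M+qH))=0$. By (T3), global sections surject onto $\mathcal O(M+qH)\otimes\mathcal O_X/\mathfrak m_x^{[q]}$. This is the fibre of $F_*\mathcal O(M+qH)$ at $x$.

### Differentiation

Fix an ample divisor $H$. For rational $t>0$, let $\mathcal D(t)$ be the set of effective $\mathbb Q$-divisors $D\sim_{\mathbb Q}H$ with $\operatorname{ord}_xD\ge t$. Put
$$\Sigma(t)=\bigcap_{D\in\mathcal D(t)}\operatorname{Supp}D,\qquad t^+=\Bigl(1+\frac1n\Bigr)t+1.$$
The closed sets $\Sigma(t)$ increase with $t$.

**Lemma 3.2.** *Assume that $H-K$ is ample and $\varepsilon(H,x)>n$. Let $Z\subset\Sigma(t)$ be a subvariety through $x$. Then $\operatorname{ord}_ZD>\frac1{2n}$ for every $D\in\mathcal D(t^+)$.*

*Proof.* Otherwise there are $m\ge1$ and a nonzero $s\in H^0(X,mH)$ with
$$\operatorname{ord}_xs\ge mt^+,\qquad\operatorname{ord}_Zs\le\frac m{2n}.$$
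For large $q$ write $2nq=um+r$ with integers $u$ and $1\le r\le m$. Consider the composite
$$\theta:\ F_*\mathcal O\bigl(K+(q+r)H\bigr)\xrightarrow{\ s^u\ }F_*\mathcal O\bigl(K+(2n+1)qH\bigr)\xrightarrow{\ T\ }\mathcal O\bigl(K+(2n+1)H\bigr).$$

Let $\zeta$ be the generic point of $Z$. Since $\operatorname{ord}_Zs^u\le um/(2n)<q$, the map $\theta$ is surjective at $\zeta$ by (T1). There are only finitely many values of $r$. So by (T4), for $q\gg0$ the source of $\theta$ is globally generated at $x$, and hence at $\zeta$. It follows that the image under $\theta$ of some global section does not vanish at $\zeta$. Let $D_1\sim K+(2n+1)H$ be its divisor.

Put $l=\lceil(2n+2)t\rceil$. Then $2nt^+=(2n+2)t+2n>l+n-1$. So for $q\gg0$,
$$\operatorname{ord}_xs^u\ge(2nq-m)t^+\ge(l+n-1)q.$$
By (T2) and (T3), $\operatorname{ord}_xD_1\ge l$.

Choose an effective $D_2\sim_{\mathbb Q}H-K$ that misses $x$. Then $(D_1+D_2)/(2n+2)$ belongs to $\mathcal D(t)$, and its support does not contain $Z$. This contradicts $Z\subset\Sigma(t)$. ∎

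### Proof of Theorem 3.1

Suppose that $\varepsilon(G,x)\le2n$. Let $a$ be the least positive integer with $a\,\varepsilon(G,x)>n$, and put $H=aG$. Then $H$ satisfies the hypotheses of the theorem, and
$$n<\varepsilon(H,x)\le2n.$$

Put $t_0=2n+1$ and $t_{i+1}=t_i^+$. For $0\le i\le n-1$,
$$t_i+n=(3n+1)(1+1/n)^i\le3n(1+1/n)^n<9n,$$
so $t_i<8n$. Counting the conditions imposed by vanishing at $x$ gives
$$\operatorname{vol}(\pi^*H-t_iE)\ \ge\ H^n-t_i^n\deg x.\tag{1}$$
The right side is positive because $\alpha_n\ge(8n)^n$. Hence $\Sigma(t_i)\ne X$.

Since $t_0>\varepsilon(H,x)$, some curve on $\tilde X$ has negative intersection with $\pi^*H-t_0E$. This curve meets $E$ and is not contained in $E$. It lies in the support of the effective divisor $\pi^*D-t_0E$ for every $D\in\mathcal D(t_0)$. So its image $C$ is a curve with $x\in C\subset\Sigma(t_0)$.

Choose irreducible components $Z_i$ of $\Sigma(t_i)$ with
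$$C\subset Z_0\subset Z_1\subset\dots\subset Z_{n-1}\subsetneq X.$$
For $n=1$ this is already a contradiction. For $n\ge2$, two consecutive members coincide, say $Z=Z_i=Z_{i+1}$. Put $t=t_{i+1}$ and $d=\dim Z\ge1$.

Let $\mathfrak b_m$ be the base ideal of $H^0(X,\mathfrak m_x^{mt}\mathcal O(mH))$. For sufficiently divisible $m$ its zero set is $\Sigma(t)$, which has $Z$ as a component. By Lemma 3.2, $\operatorname{ord}_Z\mathfrak b_m\ge m/(2n)$. By Lemma 2.2 the moving part $P_m$ of this linear system satisfies
$$P_m^n/m^n\le H^n-(2n)^{d-n}\deg_HZ.$$
By (Q3), the same upper bound holds for $\operatorname{vol}(\pi^*H-tE)$. Comparing with (1) gives
$$\deg_HZ\le(2n)^{n-d}\,t^n\deg x<(2n)^{n-1}(8n)^n\deg x\le\alpha_n\deg x.$$
This contradicts the hypothesis. ∎

The next deduction is the argument of Mustață–Schwede [MS].

**Corollary 3.3.** *Under the hypotheses of Theorem 3.1, $K+G$ is globally generated at $x$. If the field is algebraically closed and the hypotheses hold at every closed point, then $K+G$ is very ample.*

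*Proof.* The first statement follows from (T4) and the surjectivity of $T$.

For the second, let $I$ be the ideal of a subscheme of length two. By (T1) and (T2), it suffices to show that for $q\gg0$ the global sections of $K+qG$ surject onto $\mathcal O(K+qG)\otimes\mathcal O_X/I^{[q]}$.

If the support is one point $x$, then $I^{[q]}\supset\mathfrak m_x^{(n+1)q}$, and $\pi^*G-(n+1)E$ is ample.

If the support is $\{x,y\}$, then $I^{[q]}\supset\mathfrak m_x^{nq}\mathfrak m_y^{nq}$. The blow-up of both points embeds in $\mathrm{Bl}_xX\times\mathrm{Bl}_yX$. So the divisor
$$G-nE_x-nE_y=\tfrac12(G-2nE_x)+\tfrac12(G-2nE_y)$$
is ample on it.

In both cases Serre vanishing on the blow-up gives the required surjectivity. ∎

**Proof of Theorem A.** Put $G=K+mL$, so that $G-K$ is ample. By Lemma 2.1, $G-(m-2n)L$ is nef. So $G$ is ample, and $\deg_GZ\ge m-2n\ge\alpha_n$ for every positive-dimensional $Z$. Apply Corollary 3.3. ∎

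## 4. Proof of Theorem B

We may assume that $k$ is separably closed and $F$-finite. In this section "bounded" means bounded in terms of $n$ and $v$.

Put $K=K_X$ and $G=K+(2n+1)L$. This divisor is ample by Lemma 2.1. The Khovanskii–Teissier inequality gives
$$G^n\le\frac{(G\cdot L^{n-1})^n}{(L^n)^{n-1}}\le\bigl((2n+2)v\bigr)^n.$$

**Step 1: a bounded multiple of $G$ is globally generated.** Apply Corollary 3.3 to the divisor $mG-K=(m-1)G+(2n+1)L$. It shows that
$$mG\text{ is globally generated at }x\text{ whenever }m\ge\alpha_n\deg x+2.\tag{2}$$

For any $m\geq 1$, each irreducible component $Z$ of the base locus $\operatorname{Bs}|mG|$ has $\deg_GZ\le m^nG^n$. This is trivial if $Z=X$, and follows from Lemma 2.2 otherwise. By Lemma 2.3, $Z$ has a closed point of degree at most $m^nG^n$.

Let $m'$ be the least multiple of $m$ with $m'\ge\alpha_nm^nG^n+2$. Then $\operatorname{Bs}|m'G|\subset\operatorname{Bs}|mG|$, and by (2) the former contains no component of the latter. Start with $m=1$ and repeat this $n+1$ times. We obtain a bounded multiple $H$ of $G$ that is globally generated.

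**Step 2: $K+(n+1)H+A$ is very ample for every ample $A$.** This follows Keeler [Kee]. Let $\psi:X\to\mathbb P$ be the finite morphism defined by $|H|$, and put $M=K+nH+A$.

For $q\gg0$, the sheaf $\mathcal E=\psi_*F_*\mathcal O(K+q(nH+A))$ satisfies
$$H^i(\mathbb P,\mathcal E(-i))=H^i\bigl(X,K+q((n-i)H+A)\bigr)=0\qquad(i>0).$$
For $i\le n$ this is Serre vanishing, and for $i>n$ it holds by dimension. So $\mathcal E$ is 0-regular, and hence globally generated. By (T1), its quotient $\psi_*\mathcal O(M)$ is globally generated too.

Since $\psi$ is finite, we get closed immersions
$$X\subset\mathbb P_{\mathbb P}(\psi_*\mathcal O(M))\subset\mathbb P\times\mathbb P(H^0(X,M)).$$
Thus $H+M$ is very ample.

**Step 3: conclusion.** By Step 2, the divisors $H_1=K+(n+1)H+L$ and $H_2=H_1+L$ are very ample. The divisor $H_1+H_2+(4n-1)L$ is a bounded multiple of $G$, so $(H_1+H_2)^n$ is bounded.

Hence $H_1$ and $H_2$ embed $X'=(X_{\bar k})_{\rm red}$ in some $\mathbb P^r\times\mathbb P^r$, with $r$ and the degree bounded. By (Q4), $X'$ is a geometric fibre of a family of subschemes of $\mathbb P^r\times\mathbb P^r$ over a Noetherian scheme $S$ that depends only on $n$ and $v$.

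For $c\ge1$, let $S_c\subset S$ be the open set where $\mathcal O(-c-1,c)$ is ample on the fibre. These sets increase with $c$, so they stabilize at some $c_0=c_0(n,v)$. On $X'$ this line bundle is $cL-H_1$, which is ample for $c\gg0$. Therefore $c_0L-H_1$ is ample on $X'$, and hence on $X$.

For $m\ge c_0$ we can write $mL=K+(n+1)H+A$ with $A=(m+1)L-H_1$ ample. By Step 2, $mL$ is very ample. ∎

## 5. Multiplicities along arbitrary rational curves

**Proposition 5.1.** *Let $W$ be a smooth quasi-projective variety over an algebraically closed field $\kappa$. Let $f:\mathbb P^1\to W$ be nonconstant, put $x=f(0)$, and let $N$ be a positive integer with*
$$N>\dim_{[f]}\operatorname{Hom}(\mathbb P^1,W;0\mapsto x)+K_W\cdot f.$$
*Then for every effective divisor $D$ on $W$ and every closed point $y\in f(\mathbb P^1)$,*
$$\operatorname{ord}_xD\le D\cdot f+N\operatorname{ord}_yD.$$

The idea is to push $f$ out of $D$ by a deformation that is allowed $N$ simple poles.

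*Proof.* Let $j$ be the minimum of $\operatorname{ord}_{f(t)}D$ over closed points $t\in\mathbb P^1$. By semicontinuity it is attained at all but finitely many points. It suffices to show that $\operatorname{ord}_xD\le D\cdot f+Nj$. This is clear for $j=0$, so assume $j\ge1$.

Put $w=\dim W$, and let $t$ be the coordinate on $\mathbb P^1$. Make the following choices:

- distinct points $t_1,\dots,t_N\in\kappa^\times$ with $\operatorname{ord}_{f(t_i)}D=j$, and put $u_i=t-t_i$;
- étale coordinates $z_i:U_i\to\mathbb A^w$ centred at $f(t_i)$;
- vectors $v_i\in\kappa^w$ at which the degree $j$ leading form of a local equation of $D$, in the coordinates $z_i$, does not vanish.

Put $C^\circ=\mathbb P^1\setminus\{t_1,\dots,t_N\}$ and $\Lambda=\kappa[[s_1,\dots,s_N]]$.

**Step 1: a deformation problem.** Let $R$ be a local Artin $\Lambda$-algebra with residue field $\kappa$. Define $\mathcal F(R)$ to be the set of morphisms $\Phi:C^\circ\times\operatorname{Spec}R\to W$ that reduce to $f$, restrict to the constant map $x$ on $\{0\}\times\operatorname{Spec}R$, and satisfy
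$$z_i\circ\Phi=a_i+\frac{s_i}{u_i}\,v_i\quad\text{with }a_i\in(\mathcal O_{\mathbb P^1,t_i}\otimes R)^w,\qquad i=1,\dots,N.\tag{3}$$

These conditions are local on $\mathbb P^1$. Since $z_i$ is étale, giving such a $\Phi$ near $t_i$ is the same as giving an arbitrary regular lift $a_i$ of $z_i\circ f$. Away from the $t_i$ we have the usual deformation problem for a pointed map to a smooth variety.

Put $\mathcal T=f^*T_W\otimes\mathcal O(-[0])$. Across a small extension with kernel $I$, lifts of $\Phi$ therefore exist locally on $\mathbb P^1$, and they form a torsor under $\mathcal T\otimes I$. So $\mathcal F$ has tangent space $H^0(\mathcal T)$ and obstruction space $H^1(\mathcal T)$ relative to $\Lambda$.

The functor $\mathcal F$ commutes with fibre products, so it is pro-representable [Schl]. By the usual count of equations, it is represented by a ring $A$ that is a quotient of a power series ring over $\Lambda$ in $h^0(\mathcal T)$ variables by at most $h^1(\mathcal T)$ elements. Hence
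$$\dim A\ge N+\chi(\mathcal T)=N-K_W\cdot f.$$

When all $s_i$ vanish, (3) says that $\Phi$ extends to $\mathbb P^1$. So $A/(s_1,\dots,s_N)$ is the completed local ring of $\operatorname{Hom}(\mathbb P^1,W;0\mapsto x)$ at $[f]$. By hypothesis its dimension is less than $\dim A$. Thus some $s_i$ is not nilpotent in $A$.

Choose a prime $\mathfrak p$ of $A$ with $\dim A/\mathfrak p=1$ that does not contain this $s_i$. Normalizing $A/\mathfrak p$ gives a local homomorphism $A\to\kappa[[\tau]]$. We obtain a formal family $\Phi$ satisfying (3), in which $s_1,\dots,s_N\in\tau\kappa[[\tau]]$ are not all zero.

**Step 2: the equation of $D$ near a pole.** Fix $i$ with $s_i\ne0$, and drop the index. Let $g\in\kappa[[z]]$ be the expansion of a local equation of $D$. The entries of $a$ lie in the maximal ideal of $\kappa[[u,\tau]]$. With a new variable $\lambda$, write
$$g(a+\lambda v)=\sum_{r,l\ge0}c_{r,l}\,u^r\lambda^l,\qquad c_{r,l}\in\kappa[[\tau]].$$
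Setting $u=\tau=0$ gives $g(\lambda v)$. So $c_{0,j}$ is a unit, by the choice of $v$.

By (3) and the uniqueness of lifts along the étale map $z$, the series $\Phi^*g\in\kappa((u))[[\tau]]$ is obtained by substituting $\lambda=s/u$. For $l\ge1$, its coefficient of $u^{-l}$ is
$$s^l\,(c_{0,l}+c_{1,l+1}s+c_{2,l+2}s^2+\cdots).$$
For $l=j$ this has $\tau$-adic order exactly $j\operatorname{ord}_\tau s$. For $l>j$ it has strictly larger order. Consequently $\Phi^*g\ne0$, and the coefficient of the lowest power of $\tau$ in $\Phi^*g$ has a pole of order at most $j$ at $u=0$.

**Step 3: counting zeros and poles.** The pullbacks by $\Phi$ of the local equations of $D$ are elements of $\kappa(t)[[\tau]]$. They differ by units, which reduce modulo $\tau$ to the transition functions of $f^*\mathcal O(D)$. By Step 2 they are nonzero. Their lowest coefficients therefore define a nonzero rational section $\sigma$ of $f^*\mathcal O(D)$.

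The section $\sigma$ is regular on $C^\circ$ and at each $t_i$ with $s_i=0$. At the other $t_i$ it has a pole of order at most $j$. Since $\Phi^*\mathfrak m_x\subset t\,\mathcal O_{\mathbb P^1,0}[[\tau]]$, it vanishes at $0$ to order at least $\operatorname{ord}_xD$. Therefore $D\cdot f\ge\operatorname{ord}_xD-Nj$. ∎

## 6. Proof of Theorem C

Let $\phi:W\to B$ be a model of a regular Fano $n$-fold $X$, with $L=-K_W$. We do not yet assume that $X$ is geometrically reduced. Call a complete rational curve in $W$ *short* if its $L$-degree is at most $n+1$.

The following is a relative form of the chain connectedness theorem of [Cam, KMM]. We give the proof because the fibres may be singular, and because the bound must not depend on $\dim B$.

**Proposition 6.1.** *After shrinking $B$, any two closed points in the same fibre of $\phi$ are joined by a chain of at most $(n+1)(2^n-1)$ short curves.*

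*Proof.* Let $f:\mathbb P^1\to W$ be the normalization of a rational curve of degree at least $n+2$. By Lemma 2.1 it moves in a family of dimension at least $n+2$ with one point fixed. With two points fixed the dimension is still at least 2, because the fibre has dimension $n$. By (Q1b) and induction on the degree, any two points of a complete rational curve in $W$ are joined by a chain of short curves.

Extend $\phi$ to a morphism $\bar W\to\bar B$ of normal projective varieties. Consider the closure of the set of short curves in the Chow scheme of $\bar W$. It is of finite type, because $L$ is $\phi$-ample. Its members are connected and lie in fibres. Each member that meets $W$ is a union of at most $n+1$ short curves.

Apply (Q2) to this family and shrink the target. We get a dense open $W^0\subset W$ and a proper morphism $\pi:W^0\to Z$, with $Z$ affine, whose fibres are equivalence classes. Classes lie in fibres of $\phi$, so $\dim W-\dim Z\le n$. Shrink $B$ so that every fibre of $\phi$ meets $W^0$.

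Let $Y$ be a closed fibre with its reduced structure, and put $Y^0=Y\cap W^0$. It suffices to show that $\pi$ is constant on $Y^0$. For then $Y^0$ is a fibre of $\pi$, so it is proper and equals $Y$, and (Q2) gives the bound.

Suppose instead that some regular function on $Z$ pulls back to a nonconstant function $h$ on $Y^0$. Cover $Y^0$ by finitely many open sets on which $h$ is a quotient of two global sections of $aL|_Y$, with nonvanishing denominator, for a single integer $a$. Then
$$\deg(h\circ f)\le a\,(L\cdot f)$$
for every morphism $f:C\to Y$ from a smooth projective curve whose image meets $Y^0$.

Take a curve on which $h$ is nonconstant, normalize it, and compose with a power of Frobenius. This gives a pointed curve $(C,c)$ of genus $g$ and a morphism $f:C\to Y$ with
$$f(c)\in Y^0,\qquad\deg(h\circ f)>a\,g\dim W.$$
Fix $(C,c)$, and choose such an $f$ with $L\cdot f$ minimal.

Since $L\cdot f>g\dim W$, Lemma 2.1 gives a nonconstant one-parameter deformation of $f$ that fixes the image of $c$. Compactify it to a rational map $C\times\Gamma\dashrightarrow Y$, where $\Gamma$ is a smooth projective curve. Resolve this map by point blow-ups to get $\Psi:S\to Y$.

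The fibre of $S\to C$ over $c$ is connected. It consists of rational curves and a copy of $\Gamma$ that is contracted to $f(c)$. By the first paragraph, its image lies in the equivalence class of $f(c)$, and hence in $Y^0$. So $h\circ\Psi$ is regular on the preimage of a neighbourhood of $c$. It is therefore pulled back from a function on $C$, which must be $h\circ f$.

By the rigidity lemma, $C\times\Gamma\dashrightarrow Y$ is not a morphism. So $\Psi$ is nonconstant on some exceptional curve, lying over a point $\gamma\in\Gamma$. Let $f'$ be the restriction of $\Psi$ to the strict transform of $C\times\{\gamma\}$. Then
$$f'(c)\in Y^0,\qquad h\circ f'=h\circ f,\qquad L\cdot f'<L\cdot f.$$
This contradicts minimality. ∎

From now on $B$ is shrunk as in Proposition 6.1.

**Corollary 6.2.** *Let $D$ be an effective divisor on $W$, and let $Y$ be a closed fibre on which $\mathcal O(D)$ is numerically equivalent to $mL$, with $m\ge0$. For all closed points $x,y\in Y$,*
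$$\operatorname{ord}_xD+m\le\beta_n\,(\operatorname{ord}_yD+m).$$
*Here orders are computed on $W$.*

*Proof.* Put $N=2n(n+1)$. By Lemma 2.1, the normalization of any short curve satisfies the hypothesis of Proposition 5.1 with this $N$. If $x$ and $y$ lie on one short curve, then
$$\operatorname{ord}_xD+m\le(n+2)m+N\operatorname{ord}_yD\le N(\operatorname{ord}_yD+m).$$
Iterate along a chain given by Proposition 6.1. ∎

**Proof of Theorem C.** Let $X$ be geometrically reduced. After a finite separable extension of $k$, made before choosing the model, $X$ has a rational point $\xi$.

Let $s\in H^0(X,mL)$ be nonzero, and let $D\subset W$ be the closure of its divisor. On a general closed fibre $Y$ we have $\mathcal O(D)|_Y\cong\mathcal O(mL)|_Y$. Choose $y\in Y$ outside $D$, and choose $x\in Y$ in the closure of $\xi$. By semicontinuity of the order and Corollary 6.2,
$$\operatorname{ord}_\xi s\le\operatorname{ord}_xD\le\beta_nm.$$
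Thus $h^0(X,mL)\le\binom{\beta_nm+n}{n}$ for all $m\geq 1$, and so $(-K_X)^n\le\beta_n^{\,n}$.

By Theorem B, $-mK_X$ is very ample for $m=m_0(n,\beta_n^{\,n})$. The variety $X$ is geometrically integral, and its degree in this embedding is bounded in terms of $n$. Boundedness follows from (Q4). ∎

## 7. Proof of Theorem D

**Proposition 7.1.** *A regular Fano $n$-fold in characteristic $p>\beta_n$ is geometrically reduced.*

*Proof.* Take a model as in Section 6, with $k=\kappa(B)$, and put $Q=\kappa(W)$. Recall that $k$ is algebraically closed in $Q$.

Choose $g_1,\dots,g_r\in\mathcal O(B)$ whose differentials form a basis of the $Q$-span of $\{dg:g\in k\}$ in $\Omega_{Q/\kappa}$. It suffices to prove that $r=\dim B$. For then $X$ is generically smooth, and the Cohen–Macaulay scheme $X_{\bar k}$ is reduced.

For $g\in k$, write $dg=\sum_{i=1}^r(\partial_ig)\,dg_i$ with $\partial_ig\in Q$.

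*Claim: $\partial_ig\in k$ for all $g\in k$ and all $i$.*

Shrink $B$ so that $g$ is regular. Let $U\subset W$ be the dense open set where $dg_1,\dots,dg_r$ are linearly independent. The functions $\partial_ig$ are regular on $U$. Let $x,y\in U$ be closed points in the same fibre.

Complete the functions $g_i-g_i(x)$ to local coordinates at $x$. The partial derivatives of $g$ with respect to the added coordinates vanish identically. So these coordinates occur in the Taylor series of $g$ only through their $p$-th powers. Hence there is a polynomial $P$ over $\kappa$ such that
$$h=g-P(g_1,\dots,g_r)\in\mathfrak m_x^p.$$

The function $h$ comes from $B$. If $h\neq0$, apply Corollary 6.2 to its divisor on $W$, with $m=0$. This gives $p\le\beta_n\operatorname{ord}_yh$, so $\operatorname{ord}_yh\ge2$. In every case, $dh$ vanishes at both $x$ and $y$. Since $g_1,\dots,g_r$ take the same values at $x$ and $y$, we obtain $(\partial_ig)(x)=(\partial_ig)(y)$.

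Thus $\partial_ig$ is constant on the closed points of each fibre of $U\to B$. It is therefore algebraic over $k$, and so it lies in $k$. This proves the claim.

By the standard relation between differentials and $p$-bases, the elements $g_1,\dots,g_r$ are $p$-independent in $Q$, and $k\subset Q^p(g_1,\dots,g_r)$. So each $g\in k$ has a unique expression
$$g=\sum_{I\in\{0,\dots,p-1\}^r}c_I^{\,p}\,g_1^{I_1}\cdots g_r^{I_r},\qquad c_I\in Q,$$
on which the $\partial_i$ act as formal partial derivatives.

Take $I$ of maximal total degree with $c_I\ne0$. By the claim, $I!\,c_I^p=\partial^Ig$ lies in $k$. Since $I!\neq0$ and $k$ is algebraically closed in $Q$, we get $c_I\in k$. Subtracting this term and repeating shows that all $c_I$ lie in $k$.

Therefore $k=k^p(g_1,\dots,g_r)$, and so $r=\dim B$. ∎

**Proof of (1).** Assume $p>\beta_n$, and take $k$ separably closed. By Proposition 7.1, Theorem C and (Q4), $X$ embeds in some $\mathbb P^r_k$, where $r$ and the degrees of the defining equations are bounded in terms of $n$.

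By the Jacobian criterion, the non-smooth locus of $X$ is cut out in $\mathbb P^r_k$ by forms of a bounded degree $\delta$. Suppose it is nonempty. By Lemma 2.2 each of its components has degree at most $\delta^r$. By Lemma 2.3 it contains a closed point $x$ with $\deg x\le\delta^r$.

Since $k$ is separably closed, $\deg x$ is a power of $p$. So if $p>\delta^r$, then $x$ is a rational point. But a regular scheme of finite type over $k$ is smooth at its rational points, a contradiction.

**Proof of (2) and (3).** By Theorem C there is a smooth projective family of Fano $n$-folds $\mathcal X\to S$, with $S$ of finite type over $\mathbb Z$, that contains every smooth Fano $n$-fold of positive characteristic.

Let $S'\subset S$ be an integral locally closed subscheme that dominates $\operatorname{Spec}\mathbb Z$. The fibre over its generic point is a smooth Fano variety in characteristic zero. After replacing $S'$ by a dense open subset, the following hold.

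- All fibres have $H^i(\mathcal O)=0$ for $i>0$, by Kodaira vanishing and semicontinuity.
- All geometric fibres are separably rationally connected, by [Cam, KMM] and the openness of this property [Kol, IV.3.11].
- $S'$ is smooth over $\mathbb Z$. So every $\bar k$-point of $S'$ lifts to the Witt vectors of $\bar k$, and so does its fibre.
- All fibres over closed points are Frobenius split. Indeed, the reductions of a smooth Fano variety of characteristic zero are globally $F$-regular over a dense open set of closed points [SS].

Frobenius splitting of a geometric fibre $V$ means that the Frobenius map $H^n(V,\omega_V)\to H^n(V,\omega_V^{\otimes p})$ is nonzero. This is a constructible condition on $S'_{\mathbb F_p}$. It holds at all closed points, so it holds everywhere.

By Noetherian induction, $S$ is a finite union of such subschemes $S'$ and of subschemes lying over single primes. Take $p_0(n)$ larger than these primes and than the bounds in the proof of (1). Finally, Frobenius splitting implies Kodaira vanishing [MR]. ∎
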